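\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bu}{\mathbf u}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

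\title[Quotients of Definite Determinants]{Real-Zero Polynomials are Quotients of Definite Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every real-zero polynomial is the quotient of two polynomials with definite symmetric determinantal representations. No smoothness is assumed and no power is taken. The size of the matrices is bounded in terms of the degree and the number of variables. As a consequence, every rigidly convex set is the locus where two monic linear matrix polynomials have the same number of negative eigenvalues. Moreover, the construction of Netzer, Plaumann and Thom always succeeds for a suitable decomposition of the Hermite matrix.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p\in\R[x]$, $x=(x_1,\dots,x_n)$, be a \emph{real-zero polynomial}: $p(0)=1$, and $p(ta)\in\R[t]$ is real-rooted for each $a\in\R^n$. By a \emph{definite determinant} we mean a polynomial $\det(I-\cM)$, where $\cM$ is a symmetric matrix of real linear forms. Definite determinants are real-zero polynomials, but the converse fails for $n\ge3$.

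Netzer, Plaumann and Thom \cite{NPT} derive two substitutes from a decomposition $q^2\cH(p)=\cQ^T\cQ$ of the parametrized Hermite matrix of a square-free $p$. Their main theorem states that $p$ divides a definite determinant if a certain system of linear equations, built from $\cQ$, is solvable. It says nothing about the cofactor. Their second theorem is unconditional and has no cofactor, but the entries of $\cM$ are rational functions. We remove the hypothesis from the first theorem, keep the entries linear, and make the cofactor a definite determinant as well.

\begin{theorem*}
For every real-zero polynomial $p$ there are symmetric matrices $\cM$ and $\cN$ of real linear forms such that
\[
p=\frac{\det(I-\cM)}{\det(I-\cN)}.
\]
Their sizes can be bounded in terms of $n$ and $\deg p$.
\end{theorem*}

\noindent This is proved in Theorem~\ref{thm:main} and Corollary~\ref{cor:size}. Thus the real-zero polynomials and the definite determinants generate the same multiplicative group. To our knowledge this is new even for polynomials without real singularities.

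Here is the idea. Let $P=t^dp(x/t)$, where $d=\deg p$, and let $\partial P$ be its derivative in $t$. Division with remainder gives $dP/\partial P=t-\ell-w$, where $\ell$ is a linear form and $w$ vanishes at $t=\infty$. Suppose that $w=U^T(t-M)^{-1}U$ with $U,M$ linear and $M$ symmetric. Then $dP/\partial P$ is a Schur complement, hence a quotient of two characteristic polynomials, and we could argue by induction on $d$. Such a formula forces $\cH(p)$ to be a sum of squares, so it does not exist in general. We find one for a corrected matrix function $wI+\gamma D^2$ instead. The matrix $D^2$ has two diagonal blocks with the same eigenvalues, except for one additional zero. Hence the correction cancels in the quotient of the two determinants.

Section~\ref{sec:modules} collects tools for producing symmetric matrices. In Section~\ref{sec:virtual} we show that corrected formulas descend along blow-ups. In Section~\ref{sec:blowup} we separate the roots by blow-ups, guided by the minors of the Hermite matrix. Section~\ref{sec:main} combines these results.

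Several ideas are borrowed. Lemma~\ref{lem:tensor} and the exchange argument in Lemma~\ref{lem:lattice} come from Kummer \cite[Section 5]{Ku}. Lemma~\ref{lem:move} uses the matrix from \cite[Theorem 3.1]{NPT}. Tensor products of eigenvectors are a standard tool for such eigenvalue problems, see \cite{BEG}. Blow-ups were applied to the roots of hyperbolic polynomials by Kurdyka and Paunescu \cite{KP}. The cancellation above is the one behind the McKean--Singer formula \cite{MS}.

\section*{Known results}

\begin{itemize}
\item For $n=2$ no denominator is needed, by Helton and Vinnikov \cite{HV}. In general, even allowing powers of $p$ does not suffice, by Br\"and\'en \cite{Br}.
\item Kummer \cite{Ku} proved that $p$ divides a definite determinant if $P$ is strictly hyperbolic, that is, has no real singularities. Versions over other rings are in \cite{BEG,Ku2}.
\item In the strictly hyperbolic case, Kummer and Netzer \cite{KN} report a proof that the rigidly convex set is a spectrahedron. Neither \cite{Ku} nor \cite{KN} asserts that the cofactor is a definite determinant.
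\item A preprint by OpenAI \cite{OA} gives a hyperbolicity cone that is not spectrahedral, disproving the generalized Lax conjecture.
\item Quotient representations can be read off from the known constructions for quadrics \cite[Example 2.8]{NPT} and for elementary symmetric polynomials \cite{Br2}.
\end{itemize}

\section{Symmetric modules}\label{sec:modules}

In this section we give criteria for an endomorphism to be induced by a symmetric matrix.

For an irreducible smooth projective real variety $Y$ with $Y(\R)\ne\emptyset$, let $A(Y)$ be the ring of rational functions that are regular at all real points. It is a regular noetherian domain, and its maximal ideals are the real points. Let $C$ be a finite $A(Y)$-algebra whose maximal ideals all have residue field $\R$. These form a compact space, on which the elements of $C$ approximate every continuous function. Positivity will mean positivity at every point. We constantly use that
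\begin{equation}\label{eq:sos}
\text{every positive definite matrix over $C$ has the form $Q^TQ$.}
\end{equation}
Indeed, the leading principal minors are units, so it is enough to treat a scalar $f>0$. The Positivstellensatz \cite[Section 4.4]{BCR} gives sums of squares $s,s'$ with $sf=1+s'$. Then $s$ is a unit and $f=s(1+s')/s^2$.

We fix one such variety $T$ as a parameter space. It is needed only for the size bound, and the reader may take it to be a point. Let $K=\bigoplus_{j\in\mathbb Z}K_j$ be obtained from $A(T)[x]$ by inverting all nonzero homogeneous elements.

\begin{setup}\label{setup}
The graded ring $R=A[u_1,\dots,u_m]\subset K$ is of one of two types.
\begin{itemize}
\item[(a)] $A=A(T)$ and $u=x$. We put $Y'=T\times\mathbb P^{n-1}$.
\item[(b)] $A=A(Y)$, where $Y$ has function field $K_0$, and the $u_i$ generate $\fa\Lambda$. Here $\Lambda\subset K_1$ is an invertible $A$-module, and $\fa\subset A$ is the ideal of a smooth closed subscheme $Z\subsetneq Y$. We let $Y'$ be the blow-up of $Y$ along $Z$.
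\end{itemize}
Write $|u|^2=\sum u_i^2$. Let $\Sigma$ be the multiplicative set of all $|u|^{2N}+\sum f_i^2$ with $N\ge0$ and $f_i\in R_N$, and put $R'=\Sigma^{-1}R$.
\end{setup}

The real points of $\operatorname{Proj}R$ are those of $Y'$. So the Positivstellensatz gives $R'_0=A(Y')$, and $R'_j$ is the $j$-th power of the invertible module $R_1'$. An element $f\in R'_{2j}$ is called positive if $f/|u|^{2j}$ is. With this convention, \eqref{eq:sos} and its proof carry over to graded matrices over $R'$.

Now let $R$ be any graded $\R$-algebra and $F$ a graded $R[t]$-module, where $\deg t=1$. A column $v$ of elements of $F$, all of the same degree, is an \emph{eigenvector over $R$} if $tv=Mv$ for a symmetric matrix $M$ over $R_1$. We call $F$ \emph{symmetric} if it is generated over $R$ by the entries of an eigenvector. Modules that are cyclic over $R$ are symmetric. So are quotients of symmetric modules, and direct sums of symmetric modules generated in the same degree.

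\begin{lemma}\label{lem:tensor}
Let $v_1,\dots,v_k$ have the same degree and generate $F$ over $R$. Then $v$ is an eigenvector if and only if $t\otimes1-1\otimes t$ kills $\sum v_i\otimes v_i\in F\otimes_RF$.
\end{lemma}

\begin{proof}
Write $tv=M_0v$ with $M_0$ over $R_1$. The condition says that $M_0-M_0^T$ lies in the kernel of $R^{k\times k}\to F\otimes F$, so it is necessary. This kernel consists of the matrices $Q_1+Q_2^T$ with $Q_1v=Q_2v=0$. Suppose that $M_0-M_0^T$ has this form, with $Q_1,Q_2$ of degree one. Being skew, it equals $Q-Q^T$ for $Q=(Q_1-Q_2)/2$. Take $M=M_0-Q$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $C$ be as in \eqref{eq:sos}, and let $S=\bigoplus_{j\in\mathbb Z}\Lambda^j$ for an invertible $C$-module $\Lambda$. Let $F$ be a graded $S[t]$-module, finite over $S$. If $F\otimes_C\widehat C_\fm$ is symmetric for every maximal ideal $\fm$ of $C$, then $F$ is generated by an eigenvector of degree zero.
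\end{lemma}

\begin{proof}
Choose generators $v$ of degree zero, and a matrix $Q_0$ over $C$ whose rows generate their relations. Let $\mathcal G$ be the $C$-module of symmetric matrices $G$ for which $t\otimes1-1\otimes t$ kills $\sum G_{ij}v_i\otimes v_j$. Its formation commutes with completion.

After completion at $\fm$ there is a generating eigenvector $Qv$. We may take it of degree zero, since $\Lambda$ has become free. Then $Q^TQ+Q_0^TQ_0$ lies in the completion of $\mathcal G$ and is positive definite at $\fm$. Hence some element of $\mathcal G$ is positive definite at $\fm$.

By approximating a partition of unity, we find $G\in\mathcal G$ that is positive definite everywhere. Write $G=Q^TQ$. Then $Q$ has a left inverse, so $Qv$ generates $F$, and Lemma~\ref{lem:tensor} applies.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $R$ be as in Setup~\ref{setup}, and let the $R'[t]$-module $F'$ be generated by an eigenvector $v$ of degree zero. Let $F\subset F'$ be a graded $R[t]$-submodule, finite over $R$, with $R'F=F'$. Then there are $N\ge1$, $\sigma\in\Sigma$ and an eigenvector $w$ over $R$ of degree $N$ such that:
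\begin{enumerate}
\item $w$ generates $F_{\ge N}$, and its relations are generated by those with coefficients in $R_0$ or $R_1$;
\item $\sum w_i\otimes w_i=\sigma\sum v_i\otimes v_i$ in $F'\otimes F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
After truncation, $F$ is generated by a column $f=Q_1v$ of some degree $N_0\ge0$. After scaling $f$, the matrix $|u|^{2N_0}I-Q_1^TQ_1$ is positive definite, say equal to $Q_2^TQ_2$. Choose $\sigma_1\in\Sigma$ such that $g=\sigma_1Q_2v$ has entries in $F$. The tensor
\[
\beta=\sigma_1^2\sum f_i\otimes f_i+\sum g_j\otimes g_j\in F\otimes_RF
\]
localizes to $\sigma_1^2|u|^{2N_0}\sum v_i\otimes v_i$. So $t\otimes1-1\otimes t$ kills $\sigma_2\beta$ for some $\sigma_2\in\Sigma$, whose degree can be taken arbitrarily large. Expanding $\sigma_2\sigma_1^2$ and $\sigma_2$ into squares gives $\sigma_2\beta=\sum w_i\otimes w_i$ with $w_i\in F_N$. The $w_i$ include all products of the $f_j$ with monomials in $u$ of degree $N-N_0$. So they generate $F_{\ge N}$, and (2) holds.

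Regard $F$ as a module over a polynomial ring in $m$ variables over $A$, and let $N$ exceed the degrees of a generating set of relations of $f$. Powers of the ideal of the variables have linear presentations. This gives the assertion about relations in (1).

By Lemma~\ref{lem:tensor}, it remains to show that $F_{\ge N}\otimes F_{\ge N}\to F\otimes F$ is injective in degree $2N+1$. Put $e=N-N_0$ and consider
\[
u_{a_0}\cdot(u_{a_1}\cdots u_{a_e}f_i)\otimes(u_{a_{e+1}}\cdots u_{a_{2e}}f_j)\in F_{\ge N}\otimes F_{\ge N}.
\]
The outer factor can be exchanged with any inner one, so this element is symmetric in $a_0,\dots,a_{2e}$. Assign it to $u_{a_0}\cdots u_{a_{2e}}\,f_i\otimes f_j$. The assignment respects the relations, since each of them fits into one tensor factor. It therefore defines a left inverse.
\end{proof}

\section{A descent theorem}\label{sec:virtual}

In this section we define the corrected formulas from the introduction and show that denominators in $\Sigma$ can be removed from them.

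Let $R\subset K$ be a graded subring with $R_0$ of the form $A(Y)$. For $j=0,1$, let $\cC_{2j}(R)$ be the set of matrix series
\[
W=U^T(t-M)^{-1}U=\sum_{i\ge0}U^TM^iU\,t^{-i-1},
\]
where $M$ is symmetric over $R_1$ and $U$ has entries in $R_j$. Let $\cE(R)$ be the $R_0$-span of the entries of all these $(t-M)^{-1}$. We identify a series $\sum W_it^{-i-1}$ with the $K$-linear map on $K[t]$ given by $W[t^i]=W_i$.

The classes $\cC_{2j}$ are closed under sums, direct sums, and \emph{congruences} $W\mapsto Q^TWQ$ with $Q$ rectangular over $R_0$. For $Q$ over $R_1$ we have $Q^T\cC_0Q\subset\cC_2$. The Schur complement formula shows that
\begin{equation}\label{eq:schur}
(t-M-W)^{-1}\in\cC_0\quad\text{for $W\in\cC_2$ and $M$ symmetric over $R_1$.}
\end{equation}
By polarization, every element of $\cE$ is a difference of two scalars in $\cC_0$. Treating one entry at a time, we see that for every symmetric matrix $\Gamma$ over $\cE$,
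\begin{equation}\label{eq:dom}
\Gamma+\gamma I\in\cC_0\quad\text{for some scalar }\gamma\in\cC_0.
\end{equation}

\begin{definition}
Let $E=E_+\oplus E_-$ be a euclidean space with $\dim E_+-\dim E_-=1$. A \emph{Dirac matrix} is a symmetric matrix $D$ over $R_1$ that is odd, that is, interchanges $E_+$ and $E_-$. A \emph{metric} is an even positive definite matrix $G$ over $R_0$. A series $W$ is \emph{virtually positive over $R$} if
\[
W\otimes G+\gamma\,I\otimes D^2\in\cC_2(R)
\]
for some such $D,G$ and some scalar $\gamma\in\cC_0(R)$. We then say that $(D,G)$ \emph{certifies} $W$.
\end{definition}

We often omit the factor $I\otimes{}$. Taking $\dim E=1$ shows that the elements of $\cC_2$ are virtually positive. If $\varepsilon=\pm1$ on $E_\pm$, then $D\boxplus D'=D\otimes I+\varepsilon\otimes D'$ is again a Dirac matrix, with square $D^2\otimes I+I\otimes D'^2$.

\begin{lemma}\label{lem:basic}\mbox{}
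\begin{enumerate}
\item Suppose that $D^2=Q^TQ$ over $R_1$, and that $W\otimes G-Q^T\Gamma Q\in\cC_2$ for a symmetric matrix $\Gamma$ over $\cE$. Then $(D,G)$ certifies $W$.
\item Sums and congruences preserve virtual positivity.
\item If $W\otimes G+\gamma D^2$ is virtually positive, then so is $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:dom}, and it implies the claim about congruences. For sums and for (3), combine the two given pairs into $(D\boxplus D',G\otimes G')$. Then apply (1), with $Q$ obtained by stacking $D\otimes I$ on $I\otimes D'$.
\end{proof}

For the rest of this section, $R$ is as in Setup~\ref{setup}.

\begin{theorem}\label{thm:descent}
Let $W$ be a series with coefficients in $R$ that kills the ideal generated by a monic homogeneous polynomial $H\in R[t]$. If $W$ is virtually positive over $R'$, then it is virtually positive over $R$.
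\end{theorem}

The Dirac matrices we need come from the Koszul complex. Let $V=\bigoplus_{j\ge1}\bigwedge^j\R^m$, where $\bigwedge^j$ has parity $j-1$. Let $\delta$ be exterior multiplication by $u$. Then $\delta+\delta^T$ is a Dirac matrix. Its square is $|u|^2I-uu^T$ on $\R^m$ and $|u|^2I$ on the other summands. Let $\Theta=\Theta_N$ be its $N$-fold $\boxplus$-sum, acting on $V^{\otimes N}$, and put $\bu=u^{\otimes N}$.

The matrix $\Theta^2/|u|^2$ is a sum of commuting projections, and its kernel is spanned by $\bu$. Hence $\Theta$ has an odd pseudo-inverse $\Theta^+$ over $R'$, with
\[
\Theta\Theta^+=\Theta^+\Theta=I-\Pi,\qquad \Pi\Theta^+=0,\qquad \Pi=\bu\bu^T/|u|^{2N}.
\]
Moreover $\Theta^2=Q_N^TQ_N$ for a matrix $Q_N$ over $R_1$ that has the following \emph{standard rows} among its rows:
\begin{itemize}
\item $u_ie_j-u_je_i$ with $i<j$ in one tensor factor, and basis vectors of $\R^m$ in the others;
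\item $u_i$ times a basis vector of $V^{\otimes N}$ outside $(\R^m)^{\otimes N}$.
\end{itemize}

\begin{lemma}\label{lem:koszul}
Let $j\ge0$. Every matrix $\Xi$ over $R_{j+2}$ with $\Xi\bu=0$ and $\bu^T\Xi=0$ equals $Q_N^T\Xi'Q_N$ for some $\Xi'$ over $R_j$.
\end{lemma}

\begin{proof}
First consider a polynomial ring $\R[y]$ with $u=(y_1,\dots,y_c,0,\dots,0)$ and $\fm=(y)$. Let $\mathcal Z$ be the module of rows killing $\bu$. It is generated in degrees $0$ and $1$. The standard rows span $\mathcal Z_1$, by the exchange argument in Lemma~\ref{lem:lattice}. The matrices killing $\bu$ on both sides, modulo the span of the $z^Tz'$ with $z,z'\in\mathcal Z$, form the module
\[
\operatorname{Tor}_1(\fm^N,\fm^N)\cong\operatorname{Tor}_2(\fm^N,\R[y]/\fm^N).
\]
Since $\fm^N$ has a linear resolution, this vanishes in degrees above $(N+2)+(N-1)$. These degrees correspond to matrix entries of degree at least $2$. So $\Xi$ is a sum of products $z^Tz'$, and by moving variables between the factors we can use only $z,z'\in\mathcal Z_1$.

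Type (a) follows by base change. For type (b), localize at a real point and trivialize $\Lambda$. A linear change of the generators $u$, with the dual change of rows, preserves the span of the standard rows. So we may assume that $u=(1,0,\dots,0)$, where the claim is clear, or that $u=(y,0)$ with $y$ part of a regular system of parameters. In the second case the local ring is flat over $\R[y]$. The claim follows because kernels and finite intersections commute with flat base change.
\end{proof}

\begin{lemma}\label{lem:divide}
For finitely many $\zeta\in\cE(R)$ and any $k\ge1$, there is a monic homogeneous $q\in R[t]$ of degree $2k$ with $R[t]_{2k}\,\zeta/q\subset\cE(R)$ for each $\zeta$.
\end{lemma}

\begin{proof}
By iteration and direct sums, it suffices to treat $k=1$ and the entries of one $(t-M)^{-1}$. Write $M=\sum u_iM_i$ with $M_i$ symmetric over $A$. Choose $c>0$ such that all $I\pm mM_i/c$ are positive definite, and put $q=t^2-2c^2|u|^2$.

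Let $e$ be a real quadratic form in $u$ that lies between $c^2|u|^2$ and $2c^2|u|^2$ as a form in $m$ variables. For $\ell=\pm cu_i$, formula \eqref{eq:schur} gives
\begin{equation}\label{eq:quad}
\frac{t+\ell}{t^2-e}=\Bigl(t-\ell-\frac{e-\ell^2}{t+\ell}\Bigr)^{-1}\in\cC_0.
\end{equation}
Since $t-M=\frac1{2m}\sum_{i,\pm}(I\mp mM_i/c)(t\pm cu_i)$, we get $(t-M)/(t^2-e)\in\cC_0$. Applying \eqref{eq:schur} again,
\[
\frac{t^2-e}{q}(t-M)^{-1}=\Bigl(t-M-(2c^2|u|^2-e)\frac{t-M}{t^2-e}\Bigr)^{-1}\in\cC_0.
\]
Varying $e$ settles the numerators $u_iu_j$ and $t^2$. For $tu_i$, use $t(t-M)^{-1}=I+M(t-M)^{-1}$, and note that $u_i/q\in\cE$ by \eqref{eq:quad}.
\end{proof}

Let $\cC^{\rm int}_{2j}\subset\cC_{2j}(R')$ consist of the series for which $M$ can be chosen integral over $R$.

\begin{proposition}\label{prop:clear}
Every $W\in\cC_2^{\rm int}$ with coefficients in $R$ is virtually positive over $R$.
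\end{proposition}

\begin{proof}
Write $W=U'^T(t-M')^{-1}U'$, and let $t$ act on $F'=R'^k$ by $M'$. By integrality there is $\sigma_0\in\Sigma$ such that all $\sigma_0M'^iU'$ have entries in $R$. Let $F$ be the $R[t]$-module generated by the columns of $U'$ and of $\sigma_0I$. It is finite over $R$, and $f^TU'$ has entries in $R$ for all $f\in F$.

Apply Lemma~\ref{lem:lattice} with $v$ the standard basis, and let $\Phi$ be the matrix with columns $w_i$. Then
\[
M'\Phi=\Phi M,\qquad \Phi\Phi^T=\sigma I,
\]
where $M$ is symmetric over $R_1$. By the definition of $\Sigma$, we have $\sigma=\bu^TG\bu$ for a metric $G$ on $V^{\otimes N}$ over $A$.

We claim that there is a matrix $U$ over $R_1$ with
\[
\Phi U=U'\otimes\bu^TG,\qquad U(I\otimes\bu)=\Phi^TU'.
\]
The first equation is solvable, since the columns on its right lie in $F_{N+1}$. For any solution, the error in the second equation has entries in $R_{N+1}$ and is killed by $\Phi$. By Lemma~\ref{lem:lattice}(1) it equals $U_1(I\otimes\bu)$, with $U_1$ over $R_1$ and $\Phi U_1=0$. Correcting $U$ by $U_1$ proves the claim.

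It follows that $U^T(t-M)^{-1}U(I\otimes\bu)=W\otimes G\bu$. So the symmetric series
\[
\Xi=W\otimes G-U^T(t-M)^{-1}U
\]
kills $I\otimes\bu$. Since $G$ is invertible, it also follows that the entries of $R_NW$, and hence those of $R_N\Xi$, lie in $R_{N+2}\cE$.

Let $\mathcal D_j$ be the set of all $Q_N^T\Gamma Q_N$ with $\Gamma$ over $R_j\cE$. By Lemma~\ref{lem:basic}(1) and symmetrization, it suffices to show that $\Xi\in\mathcal D_0$. The matrix $\Pi_i=u_i^NI-\bu(e_i^{\otimes N})^T$ kills $\bu$, and $u_i^{2N}\Xi=\Pi_i^T\Xi\Pi_i$. Expand $\Xi$ in matrix units on the right and apply Lemma~\ref{lem:koszul}. This gives $u_i^{2N}R_N\Xi\subset\mathcal D_{3N}$ for all $i$. Hence $R_j\Xi\subset\mathcal D_j$ for large $j$.

Write $[\,\cdot\,]_+$ for the polynomial part of a series in $t^{-1}$, and $[\,\cdot\,]_-$ for the rest. Then $[t\mathcal D_j]_-\subset\mathcal D_{j+1}$. Also, $[H\Xi]_-=0$ for some monic homogeneous $H\in R[t]$. So for large $k$ we have $[q\Xi]_-\in\mathcal D_{2k}$ for all $q\in R[t]_{2k}$. Only finitely many $\zeta\in\cE$ are needed to express all these series. Choose $q$ by Lemma~\ref{lem:divide} for these $\zeta$ and for $\zeta=1/t$. Then
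\[
\Xi=[q\Xi]_-/q+[q\Xi]_+/q.
\]
The first term lies in $\mathcal D_0$. The second is a sum of terms $t^{2k-1-j}\Xi_j/q$ with $0\le j<2k$, where $\Xi_j$ has entries in $R_{j+2}$ and kills $\bu$ on both sides. It lies in $\mathcal D_0$ by Lemma~\ref{lem:koszul} and the choice of $q$.
\end{proof}

The next lemma makes the poles of a series integral, while fixing every series that kills $(H)$.

\begin{lemma}\label{lem:move}
Let $H\in R[t]$ be monic and homogeneous of degree $h\ge1$, and let $M'$ be symmetric over $R_1'$. There is an $R'$-linear map $\kappa\colon R'[t]\to R'[t]$ with $\kappa(\phi)\equiv\phi \pmod H$ such that $W\circ\kappa\in\cC_{2j}^{\rm int}$ whenever $W=U^T(t-M')^{-1}U\in\cC_{2j}(R')$.
\end{lemma}

\begin{proof}
Choose $\sigma\in\Sigma$ with $\sigma M'$ over $R$, and an integer $k$ with $2k\ge h+\deg\sigma$. For $0\le i\le k$, let $s_i\in\Sigma$ of degree $2(k-i)$ be a power of $|u|^2$ if $2i\ge h$, and $\sigma$ times such a power otherwise. Put
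\[
q(t)=\sum_{i=0}^k(-1)^{k-i}a^{k^2-i^2}s_it^{2i}.
\]
For a large constant $a$, the $i$-th term dominates at $t=a^i|u|$. So $tq(t)$ has distinct real roots at every point of $Y'(\R)$.

Split $c^{2k}q(t/c)=q_0+t^hq_1$ with $\deg_tq_0<h$, and define
\[
\Psi(t,\tau)=(t-\tau)q_0(t)+tH(t)q_1(t).
\]
This polynomial is homogeneous and monic in $t$, with coefficients in $R[\sigma\tau]$. Normalize $|u|=1$, and let $\tau$ range over a disc containing the eigenvalues of $M'$ and the roots of $H$ at all real points. As $c\to\infty$, the coefficients of $c^{-2k-1}\Psi(ct,\tau)$ tend uniformly to those of $tq(t)$. Fix $c$ so large that $\Psi$ has distinct real roots for real $\tau$ in the disc, and that $\partial_t\Psi(\tau,\tau)\ne0$ on the whole disc.

Let $\Tr$ be the trace of $R'[\tau,t]/(\Psi)$ over $R'[\tau]$. Modulo $H(\tau)$, the polynomial $\Psi$ is divisible by $t-\tau$, and $\partial_t\Psi(\tau,\tau)$ is a unit. So modulo $H(\tau)$ the factor $t=\tau$ splits off from this algebra. Let $\xi=\sum_{i\le2k}\xi_i(\tau)t^i$ be a lift of degree zero of the corresponding idempotent. Then $\kappa(\phi)=\Tr(\xi^2\phi)$ is congruent to $\phi(\tau)$ modulo $H(\tau)$.

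Let $\cH$ and $\cL$ be the Hermite and companion matrices of $\Psi$, with $M'$ substituted for $\tau$. Then $\cH$ is positive definite, $\cH\cL$ is symmetric, and $\cL$ has entries in $R$. Write $\cH=\cQ^T\cQ$ over $R'$, with the $i$-th block column of $\cQ$ of degree $i$. The matrix $M=\cQ\cL\cH^{-1}\cQ^T$ is symmetric of degree one and satisfies $M\cQ=\cQ\cL$. It is annihilated by $t\det(t-\cL)\in R[t]$. If $U_1$ is the block column $(\xi_i(M')U)_i$, then
\[
W[\kappa(\phi)]=U_1^T\cH\phi(\cL)U_1=(\cQ U_1)^T\phi(M)\,\cQ U_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $(D',G')$ certify $W$ over $R'$. In particular, the entries of $W$ lie in $|u|^2\cE(R')$.

\emph{Step 1: changing the certificate.} Let $(D,G)$ be another pair over $R'$, with $D^2=Q^TQ$. Suppose that $J$ is a homogeneous matrix such that
\begin{itemize}
\item[(i)] $J^TGJ=\sigma G'$ for some $\sigma\in\Sigma$;
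\item[(ii)] if $zJ$ lies in the row module of $D'$, then $z$ lies in that of $Q$.
\end{itemize}
We claim that $(D,G)$ certifies $W$ over $R'$. Put $J_1=(\sigma G')^{-1}J^TG$ and $J_2=I-JJ_1$. Then
\[
G=\sigma J_1^TG'J_1+J_2^TGJ_2.
\]
So for some $\gamma\in\cC_0(R')$, the series $W\otimes G$ is an element of $\cC_2(R')$ plus
\[
-\gamma\sigma(D'J_1)^T(D'J_1)+W\otimes J_2^TGJ_2.
\]
By (ii), the rows of $D'J_1$ and of $J_2$ lie in the row module of $Q$. Hence Lemma~\ref{lem:basic}(1) applies.

\emph{Step 2: a Dirac matrix over $R$.} Choose $\sigma\in\Sigma$ such that $\sigma D'$ has entries in $R_{2N+1}$, with $N\ge1$. Write $\sigma D'=\bu^T\widehat D\bu$, where $\widehat D$ is an odd symmetric matrix over $R_1$ supported on $E\otimes(\R^m)^{\otimes N}$. Put $D_1=\widehat D+\Theta$ on $E\otimes V^{\otimes N}$.

Since $\Theta^+$ changes the parity in $V^{\otimes N}$, we have $\widehat D\Theta^+\widehat D=0$. So $C=I+\Theta^+\widehat D$ is invertible. With $J=C^{-1}\bu=(I-\Theta^+\widehat D)\bu$ we compute
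\[
D_1J=|u|^{-2N}\sigma\,\bu D',\qquad \Theta^+D_1=(I-\Pi)C.
\]
By the first identity, the rows of $D_1J$ generate the row module of $D'$. By the second, every row killing $J$ lies in the row module of $D_1$. This gives (ii) for $Q=D_1$, and (i) holds for $G_1=C^T(G'\otimes I)C$. Thus $(D_1,G_1)$ certifies $W$.

\emph{Step 3: a metric over $R$.} Apply \eqref{eq:sos} to $G_1-\epsilon I$ for a small $\epsilon>0$, and clear denominators. With new $\sigma\in\Sigma$ and $N$, this gives
\[
\sigma G_1=\epsilon|u|^{2N}I+(\widehat Q\bu)^T\widehat Q\bu
\]
for a matrix $\widehat Q$ over $A$. Let $G$ be the even part of $\epsilon I+\widehat Q^T\widehat Q$, and let $D=D_1\boxplus\Theta_N$. Apply Step 1 to $(D_1,G_1)$, with $J=I\otimes\bu$ and with $Q$ obtained by stacking $D_1\otimes I$ on $I\otimes\Theta_N$. We obtain
\[
W\otimes G+\gamma D^2\in\cC_2(R'),
\]
where $D$ and $G$ are defined over $R$, and $\gamma\in\cC_0(R')$.

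\emph{Step 4: a scalar over $R$.} Realize this series and $\gamma$ by a common matrix $M'$, and apply Lemma~\ref{lem:move}. Since $W\circ\kappa=W$, we may assume that they lie in $\cC_2^{\rm int}$ and $\cC_0^{\rm int}$, respectively.

Write $\gamma=\xi^T(t-M')^{-1}\xi$, now with $M'$ integral over $R$. As before, Lemma~\ref{lem:lattice} gives $M'\Phi=\Phi M$ and $\Phi\Phi^T=\sigma I$, with $M$ symmetric over $R_1$. So $\gamma=\operatorname{tr}(C(t-M)^{-1})$ for the matrix $C=\sigma^{-1}\Phi^T\xi\xi^T\Phi$ over $R_0'$. Choose a constant $c>0$ with $cI-C$ positive definite. Then $\gamma_1=c\operatorname{tr}(t-M)^{-1}$ lies in $\cC_0(R)$, and $\gamma_1-\gamma\in\cC_0^{\rm int}$ by \eqref{eq:sos}.

Thus $W\otimes G+\gamma_1D^2$ lies in $\cC_2^{\rm int}$ and has coefficients in $R$. Proposition~\ref{prop:clear} and Lemma~\ref{lem:basic}(3) finish the proof.
\end{proof}

\section{Blow-ups and the Hermite matrix}\label{sec:blowup}

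In this section we separate the roots of a polynomial and of its derivative by blow-ups to which Theorem~\ref{thm:descent} applies.

Let $P\in A(T)[x,t]$ be homogeneous of degree $d\ge2$, monic in $t$ and square-free. Assume that it is real-rooted at every $(s,x)\in T(\R)\times\R^n$. Put $L=K[t]/(P\,\partial P)$, and let $\theta_0\in L_1$ be the class of $t$.

A \emph{general point} is a real zero $z=(s,x,t)$ of $P\,\partial P$ with $|x|=1$ and with $(s,x)$ outside a proper Zariski closed set, which we enlarge whenever necessary. The general points with given $(s,x)$ form a \emph{fibre}. By Rolle's theorem a fibre has $\nu=2d-1$ elements, and $\Tr\colon L\to K$ is summation over it. The symbols $\lesssim$ and $\asymp$ denote estimates at general points, up to positive constants.

\begin{definition}
A \emph{model} consists of
\begin{itemize}
\item a smooth projective variety $Y$ with a birational morphism to $T\times\mathbb P^{n-1}$, with ring $A=A(Y)$;
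\item an invertible $A$-module $\Lambda\subset K_1$;
\item a finite $A$-algebra $B\subset L_0$ with $K_0B=L_0$.
\end{itemize}
We put $S=\bigoplus_{j\in\mathbb Z}\Lambda^j$ and $SB=\bigoplus\Lambda^jB$. We require that there is a \emph{coordinate}, by which we mean an element $\theta\in\Lambda B$ whose differential generates $\Omega_{SB/S}$. Equivalently, $B$ is unramified over $A[\Lambda^{-1}\theta]$.
\end{definition}

The \emph{initial model} has $Y=T\times\mathbb P^{n-1}$, $\Lambda=\sum Ax_i$ and $SB=S[\theta_0]$. We write $|\Lambda|$ for the euclidean norm of a system of generators of $\Lambda$, and we fix generators $e_1,\dots,e_l$ of the $A$-module $B$.

The characteristic polynomial of an element of $B$ has coefficients in the normal ring $A$. By continuity it is real-rooted at every real point. So all maximal ideals of $B$ are real, and they form a compact space $X$ over $Y(\R)$.

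Let $y\in X$ lie over $a$. The rank $m(y)\ge1$ of $\widehat B_y$ over $\widehat A_a$ is the number of points near $y$ in a fibre near $a$. In particular, the general points are dense in $X$, and $\Tr(b)(a)=\sum_y m(y)b(y)$. We call $y$ \emph{simple} if $m(y)=1$, and \emph{multiple} otherwise. At a simple point, normality gives $\widehat B_y=\widehat A_a$. So the multiple points form the support of $\Omega_{B/A}$ in $X$, which is Zariski closed. Let $\fd\subset B$ be their vanishing ideal.

Let $\theta$ be a coordinate and $\lambda\in\Lambda B$. Nakayama's lemma, applied to the ideal of the diagonal in $B\otimes_AB$, shows that
\begin{equation}\label{eq:lip}
|\lambda(z)-\lambda(z')|\lesssim|\theta(z)-\theta(z')|
\end{equation}
for $z,z'$ in the same fibre and both near a given point of $X$.

\begin{setup}\label{blow}
Let $\tau$ be a coordinate. Let $Z\subsetneq Y$ be smooth and closed, with ideal $\fa\subset A$, and assume that $\Tr(\tau^2)\in\fa^2\Lambda^2$. Let $u$, $R$ and $Y'$ be as in Setup~\ref{setup}(b). The \emph{blow-up} of the model is given by
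\[
A'=A(Y'),\qquad \Lambda'=\fa\Lambda A',\qquad B'=A'[B,\Lambda'^{-1}\tau].
\]
Thus $R\subset S$ and $R'=S'$.
\end{setup}

Taylor expansion along $Z$ shows that
\begin{equation}\label{eq:order}
g\in\Lambda^j\ \text{ and }\ |g|\lesssim|u|^j\quad\Longrightarrow\quad g\in R_j.
\end{equation}
Since $|\tau|\lesssim|u|$, the characteristic polynomial of $\tau$ lies in $R[t]$. So $B'$ is finite over $A'$. The element $\tau$ is again a coordinate, so the blow-up is a model. The multiplicities of the points of $X'$ over a given $y\in X$ and a compatible $a'\in Y'(\R)$ add up to $m(y)$. In particular, $\fd\subset\fd'$.

\begin{lemma}\label{lem:simple}
In Setup~\ref{blow}, let $\fs\subset B$ be the vanishing ideal of the simple points over $Z(\R)$. Then $\fs$ has no zero at a multiple point. Moreover, $\fs\fd\subset\sqrt{\fa B}$.
\end{lemma}

\begin{proof}
Let $\sum b_i\otimes b_i'$ be the separability idempotent of $B$ over $A[\Lambda^{-1}\tau]$. Since $\tau$ vanishes at all points over $a\in Z(\R)$, the idempotent takes the value $\delta_{yy'}$ at each pair of these points. So $\sum b_i\Tr(b_i')-1$ takes the value $m(y)-1$ at every $y$ over $Z(\R)$. This element and $\fa$ lie in $\fs$, which proves the first claim.

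An element $b\in\fs\fd$ vanishes at all points over $Z(\R)$. So the lower coefficients of its characteristic polynomial lie in $\fa$, and $b^\nu\in\fa B$.
\end{proof}

We use Hironaka's order reduction theorem in the following form \cite[Theorem 3.69]{Ko}. Let $\mathcal J_0\ne0$ be an ideal sheaf on a smooth variety in characteristic zero. Then there is a finite sequence of blow-ups with smooth centres $Z_i$, divisors being allowed, such that $\mathcal J_i\subset\mathcal I_{Z_i}^2$ and the last ideal has order less than $2$ everywhere. Here $\mathcal J_{i+1}$ is the pull-back of $\mathcal J_i$ divided by the square of the exceptional ideal.

\begin{proposition}\label{prop:resolve}
Finitely many blow-ups as in Setup~\ref{blow} lead from the initial model to a model without multiple points.
\end{proposition}

\begin{proof}
Let $k$ be the least number of points of $X$ over a point of $Y(\R)$. We show how to increase $k$ if $k<\nu$. Let $f\in A$ be the sum of the principal minors of size $k+1$ of the Hermite matrix $(\Tr(e_ie_j))$. By the Cauchy--Binet formula, $f$ is the sum of the squares of the minors of size $k+1$ of $(e_i(z))_{i,z}$, where $z$ runs through a fibre. So $f\ge0$, and $f(a)=0$ if and only if there are exactly $k$ points over $a$.

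We first construct a coordinate $\tau$ with
\begin{equation}\label{eq:small}
\tau^2\lesssim f|\Lambda|^2.
\end{equation}
Let $\theta$ be any coordinate, and let $f(a)=0$. By the Chinese remainder theorem, there is $b\in B$ that separates the points over $a$ and whose differential generates $\Omega_{B/A}$ at them. Choose $g\in\Lambda$ generating $\Lambda$ at $a$, and put
\[
\tau_a=g\det\begin{pmatrix}\bigl(\Tr b^{i+j}\bigr)_{0\le i<k,\ 0\le j\le k}\\ 1\quad b\quad\cdots\quad b^k\end{pmatrix}.
\]
Expanding the traces row by row shows that $\tau_a$ satisfies \eqref{eq:small}. At $a$ the determinant, as a polynomial in $b$, is a nonzero multiple of $\prod_y(b-b(y))$. Its roots are simple. Hence $d\tau_a=c_a\,d\theta$, where $c_a\in B$ is nonzero at the multiple points over $a$.

Choose finitely many $a$ such that $\sum c_a^2>0$ at all multiple points with $f=0$. Put $\tau=\sum c_a\tau_a+cf\theta$ for a constant $c$. All $\tau_a$ vanish where $f=0$, so $d\tau/d\theta>0$ at those multiple points. By compactness, this holds at all multiple points once $c$ is large. So $\tau$ is a coordinate satisfying \eqref{eq:small}. It is nonzero because multiple points exist.

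Apply order reduction to an ideal sheaf that extends $\Tr(\tau^2)\Lambda^{-2}\subset A$. This gives a sequence of blow-ups as in Setup~\ref{blow}, all with the same $\tau$. Denote the last model by primes. A nonnegative function of order less than $2$ has no real zeros, so $\Tr(\tau^2)\asymp|\Lambda'|^2$.

Suppose that $X'$ has only $k$ points over some $a'\in Y'(\R)$, and let a fibre approach $a'$. Among any $k+1$ of its points, two approach the same point of $X'$. For these two, $|\tau(z)-\tau(z')|=o(|\Lambda'|)$. By \eqref{eq:lip} on the old model, $|\Lambda|\,|e_i(z)-e_i(z')|=o(|\Lambda'|)$ for all $i$. So $f|\Lambda|^2=o(|\Lambda'|^2)$, which contradicts \eqref{eq:small}.
\end{proof}

We fix such a chain of models. For $\lambda\in\Lambda B$, an \emph{eigenvector for $\lambda$} is an eigenvector with entries in $B$, where $t$ acts as $\lambda$.

\begin{lemma}\label{lem:eigen}
Consider a model in the chain, a coordinate $\theta$, and $\lambda\in\Lambda B$.
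\begin{enumerate}
\item There is an eigenvector $v$ for $\lambda$ over $S[\theta]$ with $v^Tv=1$.
\item There is an eigenvector for $\lambda$ over $S$ whose entries generate an ideal containing a power of $\fd$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $B$ is unramified over $A[\Lambda^{-1}\theta]$, with trivial residue field extensions. So its completions are direct sums of cyclic modules, each stable under $\lambda$. By Lemma~\ref{lem:local}, some eigenvector $v$ generates $SB$, and then $v^Tv>0$. Write $(v^Tv)^{-1}=b^Tb$ and replace $v$ by $v\otimes b$.

(2) We use descending induction along the chain. In the last model $B$ is unramified over $A$, and the argument for (1) applies. Now consider Setup~\ref{blow}. It suffices to treat $\lambda=\tau$. Indeed, suppose that $Mw=\tau w$, and that $\widetilde M(\tau)v=\lambda v$ as in (1). Then $v\otimes w$ is an eigenvector for $\lambda$ of the symmetric matrix $\widetilde M(M)$, and it generates the same ideal as $w$.

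Let $F'\subset S'B'$ be the ideal generated by an eigenvector for $\tau$ given by induction. Tensoring this vector with generators of $B'$ shows that $F'$ is symmetric. Apply Lemma~\ref{lem:lattice} to $F=F'\cap R[B,\tau]$, which contains a power $\fd^j$. Then $SF_N$ is a symmetric ideal of $SB$ containing $\fa^N\fd^j$. By Lemma~\ref{lem:simple}, it contains $(\fs\fd)^i$ for some $i$.

The ideal $SF_N+\fd^iSB$ agrees with $SF_N$ at the multiple points, and with $SB$ at the simple points. So its completions over $A$ are direct sums of cyclic modules and of direct summands of symmetric modules. Lemma~\ref{lem:local} now gives the required eigenvector.
\end{proof}

\section{Quotients of definite determinants}\label{sec:main}

We now apply the descent theorem along the chain of models. With $P$ as in Section~\ref{sec:blowup}, write
\begin{equation}\label{eq:w}
\frac{dP}{\partial P}=t-\ell-w,\qquad w=\Tr\frac{r}{t-\theta_0},
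\end{equation}
where $\ell$ is a linear form and $r\in L_2$. The series $w$ has coefficients in $A(T)[x]$. The element $r$ vanishes at the roots $\lambda_i$ of $P$. Differentiating $\partial P/P$ shows that at a root $\mu$ of $\partial P$,
\[
r(\mu)=d\Big/\sum_i(\mu-\lambda_i)^{-2}.
\]
By interlacing, $r(\mu)$ is comparable to the squared distance from $\mu$ to the nearest other root of $P\,\partial P$.

We call $\rho\in L_2$ \emph{regular} on a model if $\Tr(\rho B)\subset\Lambda^2$. At a simple point $y$ this implies $\rho\in\Lambda^2B_y$. The element $r$ is regular on the initial model.

\begin{lemma}\label{lem:weights}
The following statements hold for every model in the chain.
\begin{enumerate}
\item If $y$ is simple, then $\beta r=h^2$ for some $h\in L_1$ and some $\beta\in B$ with $\beta\ge0$ and $\beta(y)>0$.
\item If $y$ is multiple, then $b^2r$ is regular for some $b\in B$ with $b(y)\ne0$. For every coordinate $\theta$, and for general $z$ near $y$ with $\partial P(z)=0$,
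\[
r(z)\asymp\min_{z'}|\theta(z)-\theta(z')|^2.
\]
Here $z'$ runs through the other points near $y$ in the fibre of $z$.
\item Let the next blow-up be as in Setup~\ref{blow}. If $b\in B$ is such that $b^2r$ is regular, and $b_1\in\fs$, then $\Tr(b_1^2b^2r\,\tau^jB)\subset R_{j+2}$ for all $j\ge0$. In particular, $b_1^2b^2r$ is regular on the blow-up.
\end{enumerate}
\end{lemma}

\begin{proof}
We first derive (3) from (2). Near a multiple point we have $r\lesssim|u|^2$, because $|\tau|\lesssim|u|$. Near a simple point we have $b^2r\lesssim|\Lambda|^2$. There $b_1$ is an analytic function on $Y(\R)$ that vanishes on $Z(\R)$, so $|b_1||\Lambda|\lesssim|u|$. By compactness, $b_1^2b^2r\lesssim|u|^2$ everywhere. Now (3) follows from \eqref{eq:order}.

Next, (1) holds at a simple point $y$ whenever $r\in\Lambda^2B_y$ and either $r=0$ or $r\asymp|\Lambda|^2$ near $y$. In the first case take $\beta=b^2$, where $br=0$ and $b(y)\ne0$. In the second take $\beta=b^2r/g^2$, where $g$ generates $\Lambda$ locally and $b$, with $b(y)\ne0$, clears denominators.

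So (1) and (2) hold for the initial model. Note that the choice of $\theta$ in (2) is irrelevant, by \eqref{eq:lip}. Now pass to a blow-up, and let $y'\in X'$ lie over $y$. If $y$ is simple, then so is $y'$, and (1) is inherited.

Let $y$ be multiple. By (3) and Lemma~\ref{lem:simple}, some $b^2r$ with $b(y')\ne0$ is regular on the blow-up. Distinct points of $X'$ with the same images in $X$ and in $Y'$ are separated by $\tau/g'$, where $g'$ generates $\Lambda'$ locally. So for $z$ near $y'$, those $z'$ in (2) that are not near $y'$ satisfy $|\tau(z)-\tau(z')|\asymp|\Lambda'|$. If $y'$ is multiple, the minimum is therefore attained near $y'$, which proves (2). If $y'$ is simple, then $r=0$ or $r\asymp|\Lambda'|^2$ near $y'$, which proves (1).
\end{proof}

For $\rho\in L_2$ and $\lambda\in\Lambda B$, we consider the weighted Hermite series
\[
W(\rho,\lambda)=\Bigl(\Tr\frac{\rho\,e_ie_j}{t-\lambda}\Bigr)_{i,j}.
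\]
Replacing the $e_i$ by any other elements of $B$ amounts to a congruence. In particular, so does multiplying $\rho$ by a square in $B$.

\begin{lemma}\label{lem:change}
If $W(\rho,\theta)$ is virtually positive over $S$ for a coordinate $\theta$, then so is $W(\rho,\lambda)$ for every $\lambda\in\Lambda B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:eigen}(1), we have $\widetilde M(\theta)v=\lambda v$ and $v^Tv=1$, where $\widetilde M$ is symmetric over $S[t]_1$. Write $e_iv=\sum_ac_{ia}e_a$ with columns $c_{ia}$ over $A$. For a matrix series $W=(W_{ab})$, whose entries may themselves be matrices, define
\[
W^\sharp_{ij}[\phi]=\sum_{a,b}W_{ab}\bigl[c_{ia}^T\,\phi(\widetilde M)\,c_{jb}\bigr].
\]
This operation is linear, and $W(\rho,\theta)^\sharp=W(\rho,\lambda)$. It preserves $\cC_0$ and $\cC_2$. Indeed, if $W_{ab}=U_a^T(t-M)^{-1}U_b$, then $W^\sharp$ is given by the matrix $\widetilde M(M)$ and the blocks $\sum_ac_{ia}\otimes U_a$. Applying it to a certificate gives
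\[
W(\rho,\lambda)\otimes G+(\gamma I)^\sharp\otimes D^2\in\cC_2(S).
\]
Now use Lemma~\ref{lem:basic}(1).
\end{proof}

\begin{proposition}\label{prop:positive}
Consider a model in the chain, and let $b\in B$ be such that $\rho=b^2r$ is regular. Then $W(\rho,\lambda)$ is virtually positive over $S$ for every $\lambda\in\Lambda B$.
\end{proposition}

\begin{proof}
It suffices to find, for each $y\in X$, some $\beta\in B$ with $\beta\ge0$ and $\beta(y)>0$ for which $W(\beta\rho,\lambda)$ is virtually positive. Indeed, a finite sum of such $\beta$ is positive on $X$. Its inverse is a sum of squares, and Lemma~\ref{lem:basic}(2) applies.

Let $y$ be simple. Lemma~\ref{lem:weights}(1) gives $\beta_0\rho=h^2$ with $\beta_0\ge0$ and $\beta_0(y)>0$. Since $B_y$ is normal, $h\in\Lambda B_y$. After multiplying $\beta_0$ by a square that is nonzero at $y$, we have $h\in\Lambda B$.

By Lemma~\ref{lem:eigen}(2), there are eigenvectors that are nonzero at $y$, one for $\lambda$ and one for an element of $\Lambda B$ that separates the points of each fibre. Let $v$ be their tensor product, and write $Mv=\lambda v$. The vectors $v(z)$ in a fibre are pairwise orthogonal. So the columns $U_i=\Tr(e_ihv)$ over $S_1$ satisfy
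\[
U_i^T(t-M)^{-1}U_j=\Tr\frac{h^2\,v^Tv\,e_ie_j}{t-\lambda}.
\]
Thus $\beta=\beta_0v^Tv$ works. This settles the last model, and we continue by descending induction.

Let $y$ be multiple, and let the next blow-up be as in Setup~\ref{blow}. Choose $b_1\in\fs$ with $b_1(y)\ne0$. By Lemma~\ref{lem:weights}(3) and induction, $W(b_1^2\rho,\tau)$ is virtually positive over $S'=R'$. By the same lemma, its coefficients lie in $R$. It kills the ideal generated by the characteristic polynomial of $\tau$. By Theorem~\ref{thm:descent}, it is virtually positive over $R\subset S$. Lemma~\ref{lem:change} now shows that $\beta=b_1^2$ works.
\end{proof}

We can now prove the main theorem. The statement in the introduction is obtained by letting $T$ be a point, taking $P=t^dp(x/t)$, and setting $t=1$.

\begin{theorem}\label{thm:main}
Let $P\in A(T)[x,t]$ be homogeneous in $(x,t)$, monic in $t$, and real-rooted at every point of $T(\R)\times\R^n$. Then there are symmetric matrices $\cM,\cN$ of linear forms in $x$, with coefficients in $A(T)$, such that
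\[
P\cdot\det(t-\cN)=\det(t-\cM).
\]
\end{theorem}

\begin{proof}
By taking direct sums, we see that the quotients of such characteristic polynomials form a group $\mathcal G$. We show that $P\in\mathcal G$ by induction on $d=\deg P$, the case $d\le1$ being clear. Since $A(T)[x]$ is normal, the monic factors of $P$ over $K$ satisfy the hypotheses too. So we may assume that $P$ is square-free.

By Proposition~\ref{prop:positive} for the initial model, the series $w$ from \eqref{eq:w} is virtually positive over the ring $R'$ of Setup~\ref{setup}(a). By Theorem~\ref{thm:descent}, it is virtually positive over $R=A(T)[x]$. Let $(D,G)$ certify it. Since $cG^{-1}-I$ is a sum of squares for a large constant $c$, there is $\gamma$ with
\[
W=wG+\gamma DG^{-1}D\in\cC_2(R).
\]
Let $W_\pm=U_\pm^T(t-M)^{-1}U_\pm$ be the diagonal blocks of $W$, and write $G_\pm^{-1}=Q_\pm^TQ_\pm$. By Sylvester's determinant identity, $\det(t-\ell-G_\pm^{-1}W_\pm)$ agrees up to a power of $t-\ell$ with
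\[
\det(t-\ell-Q_\pm W_\pm Q_\pm^T)=
\frac{1}{\det(t-M)}\det\begin{pmatrix}t-\ell&-Q_\pm U_\pm^T\\-U_\pm Q_\pm^T&t-M\end{pmatrix}.
\]
So it lies in $\mathcal G$.

On the other hand, $G^{-1}W=w+\gamma\Delta$ with $\Delta=(G^{-1}D)^2$. The blocks $\Delta_+$ and $\Delta_-$ are the products of the same two rectangular matrices in opposite orders. Since $\dim E_+-\dim E_-=1$, we have $\det(z-\gamma\Delta_+)=z\det(z-\gamma\Delta_-)$. Taking $z=t-\ell-w$ gives
\[
\frac{dP}{\partial P}=\frac{\det(t-\ell-G_+^{-1}W_+)}{\det(t-\ell-G_-^{-1}W_-)}\in\mathcal G.
\]
Finally, $\partial P/d\in\mathcal G$ by induction.
\end{proof}

\begin{corollary}\label{cor:size}
For all $n,d$ there is $k$ such that every real-zero polynomial of degree at most $d$ in $n$ variables is a quotient of two definite determinants of size at most $k$.
\end{corollary}

\begin{proof}
After scaling $x$, all coefficients lie in $[-1,1]$. These real-zero polynomials form a compact semialgebraic set. By the finiteness theorem \cite[Theorem 2.7.2]{BCR}, it is a finite union of basic closed sets. Each of these is a projection of a compact real algebraic set.

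Resolve the singularities of the projective closures of the irreducible components, and use induction on the dimension for the singular loci. This exhibits our set as a finite union of images of sets $T(\R)$, under maps with components in $A(T)$. Apply Theorem~\ref{thm:main} to $t^dp(x/t)$ for each of these families, and evaluate at the points of $T(\R)$.
\end{proof}

\begin{corollary}
Let $p=\det(I-\cM)/\det(I-\cN)$. The rigidly convex set of $p$ consists of those $a\in\R^n$ for which $I-\cM(a)$ and $I-\cN(a)$ have the same number of negative eigenvalues.
\end{corollary}

\begin{proof}
The difference of the two numbers counts the zeros of $p(sa)$ with $0<s<1$. The rigidly convex set consists of the points for which there are none.
\end{proof}

Finally, the hypothesis of \cite[Theorem 2.5]{NPT} can always be met. Let $\cH(p)$ and $\cL_t$ be the Hermite and companion matrices of $P=t^dp(x/t)$.

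\begin{corollary}
Let $p$ be a square-free real-zero polynomial. There are a homogeneous polynomial $q\ne0$, a decomposition $q^2\cH(p)=\cQ^T\cQ$ over $\R[x]$, and a symmetric matrix $\cM$ of linear forms with $\cM\cQ=\cQ\cL_t$. They can be chosen so that $\det(I-\cM)/p$ is a definite determinant.
\end{corollary}

\begin{proof}
Let $P\det(t-\cN_0)=\det(t-\cM_0)$, where $\cM_0$ has size $k$. Choose a homogeneous column $v$ over $\R[x,t]/(P)$ with $\cM_0v=tv$ that is nonzero on every irreducible component. Then $v^Tv$ is positive at general real zeros of $P$, so its norm $q\in\R[x]$ is nonzero.

The column $w=(q/v^Tv)\,v\otimes v$ is an eigenvector of $\cM=\cM_0\otimes I_k$, and $w^Tw=q^2$. Let $\cQ$ be the matrix of $f\mapsto\Tr(fw)$ in the basis $1,t,\dots,t^{d-1}$. Then $\cM\cQ=\cQ\cL_t$. Eigenvectors for distinct roots are orthogonal, so $\cQ^T\cQ=q^2\cH(p)$. The cofactor is $\det(I-\cM_0)^{k-1}\det(I-\cN_0)$.
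\end{proof}

\begin{remarks}
(1) The correction term is needed. If $w\in\cC_2(\R[x])$, then $\partial P/P=U^T(t-M)^{-1}U$ by \eqref{eq:schur}. Hence $\cH(p)=\cQ^T\cQ$ with $\cQ=(U,MU,\dots,M^{d-1}U)$. But the Hermite matrix need not be a sum of squares, see Saunderson \cite{Sa}.

(2) The denominator cannot be dropped, even after passing to a power of $p$, by \cite{Br}. Nor can one always make $I-\cN$ positive semidefinite on the rigidly convex set of $p$. That set would then be the spectrahedron defined by $I-\cM$, contrary to \cite{OA}.

(3) The proof does not give an explicit value for the bound in Corollary~\ref{cor:size}, and we do not know its order of growth.
\end{remarks}

\begin{thebibliography}{99}
\bibitem{BEG} H.~Bass, D.~R.~Estes and R.~M.~Guralnick, \emph{Eigenvalues of symmetric matrices and graphs}, J. Algebra 168 (1994).
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
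\bibitem{Br} P.~Br\"and\'en, \emph{Obstructions to determinantal representability}, Adv. Math. 226 (2011).
\bibitem{Br2} P.~Br\"and\'en, \emph{Hyperbolicity cones of elementary symmetric polynomials are spectrahedral}, Optim. Lett. 8 (2014).
\bibitem{HV} J.~W.~Helton and V.~Vinnikov, \emph{Linear matrix inequality representation of sets}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{Ko} J.~Koll\'ar, \emph{Lectures on Resolution of Singularities}, Ann. of Math. Stud. 166, Princeton University Press, 2007.
\bibitem{Ku} M.~Kummer, \emph{Determinantal representations and B\'ezoutians}, Math. Z. 285 (2017); arXiv:1308.5560.
\bibitem{Ku2} M.~Kummer, \emph{Eigenvalues of symmetric matrices over integral domains}, J. Algebra 466 (2016); arXiv:1511.01048.
\bibitem{KN} M.~Kummer and T.~Netzer, \emph{The generalized Lax conjecture for strictly hyperbolic polynomials}, arXiv:2609.24542.
\bibitem{KP} K.~Kurdyka and L.~Paunescu, \emph{Hyperbolic polynomials and multiparameter real-analytic perturbation theory}, Duke Math. J. 141 (2008).
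\bibitem{MS} H.~P.~McKean and I.~M.~Singer, \emph{Curvature and the eigenvalues of the Laplacian}, J. Differential Geom. 1 (1967).
\bibitem{NPT} T.~Netzer, D.~Plaumann and A.~Thom, \emph{Determinantal representations and the Hermite matrix}, Michigan Math. J. 62 (2013); arXiv:1108.4380.
\bibitem{OA} OpenAI, \emph{A nonspectrahedral hyperbolicity cone}, preprint, September 2026, github.com/openai/math.
\bibitem{Sa} J.~Saunderson, \emph{Certifying polynomial nonnegativity via hyperbolic optimization}, SIAM J. Appl. Algebra Geom. 3 (2019).
\end{thebibliography}

\end{document}
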